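\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\H{\mathcal H}
\def\E{\mathcal E}
\def\F{\mathcal F}
\def\e{\varepsilon}
\def\de{\delta}
\def\om{\omega}
\def\pa{\partial}
\def\Id{{\rm Id}}
\def\cc{\subset\subset}
\renewcommand{\a}{\alpha}
\renewcommand{\d}{\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Dev}{Dev}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Div}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Finiteness theorems for bubble clusters]{Linear complexity and finiteness theorems\\ for isoperimetric bubble clusters}
\author{Claude}
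\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an isoperimetric $N$-cluster in $\R^n$ has at most $C(n)\,N$ connected bubbles, empty chambers included, whatever the prescribed volumes are. In $\R^3$ the numbers of faces, edges and vertices are also at most $C\,N$, and for each $N$ the isoperimetric $N$-clusters of all possible volumes fall into finitely many classes under diffeomorphisms of $\R^3$. This answers Almgren's classification problem in the sense of finiteness, which was known for volumes in a compact set. The main tool is a volume-fixing inequality whose constant depends on the dimension only. As a further application, we show that among the partitions of $\R^3$ into cells of volume at most one there is one of least area per unit volume which is minimizing under compact changes and satisfies Plateau's laws.
\end{abstract}

\maketitle

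\tableofcontents

\section{Introduction}

\subsection{Overview}
Almgren \cite{Alm} proved that any $N$ volumes in $\R^n$ can be enclosed and separated by a cluster of least perimeter. In \cite[VI.1(6)]{Alm} he asked for a classification of these clusters as the volumes vary. For $N\le n+1$ the minimizers are the standard bubbles; see \cite{HMRR,MN} and, for the full range, the recent preprint \cite{Wang}. For general $N$ no explicit list is expected. It is not even known whether the chambers of a minimizer are connected \cite{SM,CDM}.

Cicalese, Leonardi and Maggi \cite{CLM} (for $n=2$) and Leonardi and Maggi \cite{LM} (for $n=3$) approached Almgren's problem as a finiteness question. They showed that minimizers with volumes close to a given vector have finitely many diffeomorphism types. Colombo and Spolaor \cite{CS} gave a quantitative bound on the number of vertices, again for fixed $N$ and for volumes in a compact subset of $(0,\infty)^N$. These results rely on Almgren's volume-fixing variations. The constants in that construction depend on the cluster, and it gives no control when $N\to\infty$ or when the ratio of two volumes tends to zero.

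In this paper we remove both restrictions. We show that the complexity of an isoperimetric cluster is at most linear in $N$, with a dimensional constant, and that in $\R^3$ the number of types is finite over the whole space of volumes.

\subsection{Clusters and partitions}
Let $n\ge2$. A {\it partition} of an open set $A\subset\R^n$ is a finite or countable Lebesgue partition $\E=\{\E(h)\}_h$ of $A$ such that
\[
P(\E;B)=\frac12\sum_hP(\E(h);B)<\infty\qquad\forall B\cc A\,.
\]
The sets $\E(h)$ are its {\it chambers}. We denote by $\pa\E$ the support of the measure $P(\E;\cdot)$, and we set $\d(\E,\F)=\frac12\sum_h|\E(h)\Delta\F(h)|$. Convergence of partitions means $L^1_{\rm loc}$-convergence of each chamber.

A {\it competitor} for $\E$ in a ball $B$ is a partition, possibly with new labels, that agrees with $\E$ outside a compact subset of $B$. We call $\E$ {\it $\Lambda$-minimizing in $A$} if
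\begin{equation}\label{lambda}
P(\E;B)\le P(\F;B)+\Lambda\,\d(\E,\F)
\end{equation}
for every ball $B\cc A$ and every competitor $\F$ in $B$. Merging two chambers never increases perimeter. It is therefore enough to test \eqref{lambda} on competitors that use, in $B$, only labels already present there.

An {\it $N$-cluster} is a partition $\{\E(h)\}_{h=0}^N$ of $\R^n$ such that $P(\E)=P(\E;\R^n)$ and $\vol(\E)=(|\E(h)|)_{h=1}^N$ are finite. The chamber $\E(0)$ is the {\it exterior}. We set
\[
I(m)=\inf\{P(\E):\vol(\E)=m\}\,,\qquad m\in[0,\infty)^N\,,
\]
and we call $\E$ {\it isoperimetric} if its volumes are positive and $P(\E)=I(\vol(\E))$. By \cite{Alm}, see also \cite[Part IV]{Mag}, the infimum is always attained. An isoperimetric cluster has open chambers and bounded boundary, and outside a closed $\H^{n-1}$-null set $\pa\E$ is a smooth hypersurface with locally constant mean curvature.

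A {\it bubble} of $\E$ is a bounded connected component of $\R^n\setminus\pa\E$. Bounded components of the exterior (empty chambers) count as bubbles. Unless otherwise stated, $c$ and $C$ denote positive constants depending only on $n$, and $\om_n$ is the volume of the unit ball.

\subsection{Plateau's laws}
Let $Y\subset\R^3$ be the union of three half-planes meeting at equal angles along a line through the origin. Let $T$ be the cone over the edges of a regular tetrahedron centered at the origin. A {\it model cone} is either the empty set, a plane through the origin, or a rotated copy of $Y$ or $T$. A relatively closed subset $S$ of an open set $A\subset\R^3$ is a {\it Plateau set} if near each point of $A$ it is the image of a model cone under an ambient $C^{1,\a}$-diffeomorphism. Here $\a\in(0,1)$ is a fixed exponent, see Theorem \ref{thm taylor}.

By Taylor's theorem \cite{Tay}, boundaries of isoperimetric clusters in $\R^3$ are Plateau sets. The {\it faces}, {\it edges} and {\it vertices} of $S$ are the connected components of the sets of points where $S$ is modeled on a plane, on $Y$ and on $T$ respectively. Together with the components of $A\setminus S$, they are the {\it strata} of $S$.

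\subsection{The finiteness theorems and some applications}
The connectedness conjecture predicts that an isoperimetric $N$-cluster has exactly $N$ bubbles. Our first result proves this up to a dimensional factor.

\begin{theorem}\label{thm bubbles}
For every $n\ge2$ there is a constant $C(n)$ such that, for all $N$ and all volumes, every isoperimetric $N$-cluster in $\R^n$ has at most $C(n)\,N$ bubbles.
\end{theorem}

We say that two $N$-clusters in $\R^3$ have the same {\it type} if a $C^{1,\a}$-diffeomorphism of $\R^3$ maps each chamber of the first onto the corresponding chamber of the second. This relation is finer than the one in \cite{LM}, which compares the boundaries only.

\begin{theorem}\label{thm main}
There is an absolute constant $C$ such that the following holds for every $N$.
\begin{enumerate}
\item[(i)] Every isoperimetric $N$-cluster in $\R^3$ has at most $C\,N$ faces, edges and vertices.
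\item[(ii)] The isoperimetric $N$-clusters in $\R^3$, with volumes ranging over all of $(0,\infty)^N$, have finitely many types.
\end{enumerate}
\end{theorem}

The linear rates are clearly optimal. Both theorems are based on the following inequality, in which $N$ does not enter the constant.

\begin{theorem}\label{thm fixing}
For every $n\ge 2$ there is $L=L(n)$ such that, for all $N$, all $m\in(0,\infty)^N$ and all $m'\in[0,\infty)^N$,
\begin{equation}\label{fixing}
I(m)\le I(m')+\frac{L}{r_{\min}}\sum_{h=1}^N|m_h-m_h'|\,,\qquad r_{\min}=\min_h m_h^{1/n}\,.
\end{equation}
In particular, an isoperimetric cluster with volumes $m$ is $(2L/r_{\min})$-minimizing in $\R^n$.
\end{theorem}

A first application is a classification of single bubbles which is uniform in $N$. Let $U$ and $U'$ be bounded components of the complements of two Plateau sets $S$ and $S'$ in $\R^3$. We say that they have the same {\it shape} if a $C^{1,\a}$-diffeomorphism $f$ of $\R^3$ satisfies $f(U)=U'$, and $f^{-1}(S')=S$ near $\overline U$.

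\begin{theorem}\label{thm shapes}
Every bubble of an isoperimetric cluster in $\R^n$ has volume at least $c(n)\,r_{\min}^n$. Moreover, for each $M\ge1$, the bubbles with volume at most $M\,r_{\min}^3$ in all isoperimetric clusters in $\R^3$, with any number of chambers, have finitely many shapes.
\end{theorem}

In particular, the chambers of all equal-volume minimizers in $\R^3$ have a universally bounded number of components and of faces.

The second application concerns Kelvin's problem. Morgan \cite{Mor} constructed partitions of $\R^n$ into unit volumes with least perimeter per unit volume, allowing disconnected regions. This notion of optimality is insensitive to compact changes, so by itself it implies no regularity. We obtain a regular solution of the version of the problem in which cells have volume {\it at most} one. Call {\it foam} a partition of $\R^3$ whose chambers all have volume at most one, and set
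\[
\kappa=\inf\Big\{\liminf_{R\to\infty}\frac{P(\F;(-R,R)^3)}{(2R)^3}:\ \F\mbox{ is a foam}\Big\}\,.
\]

\begin{theorem}\label{thm kelvin}
There exists a foam $\E$ with the following properties.
\begin{enumerate}
\item[(i)] $P(\E;B)\le P(\F;B)$ for every ball $B$ and every foam $\F$ that is a competitor in $B$.
\item[(ii)] $P(\E;Q)\le\kappa R^3+6R^2$ for every open cube $Q$ of side $R$. In particular $\E$ attains $\kappa$.
\item[(iii)] $\pa\E$ is a Plateau set whose faces have constant mean curvature. The chambers are connected, have volume at least $c$ and diameter at most $C$, and have finitely many shapes.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not prove that the cells in Theorem \ref{thm kelvin} have volume exactly one, and the connectedness conjecture remains open. Our constants come from compactness arguments and are not explicit.
\end{remark}

\subsection{Organization of the paper}
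In section \ref{sec partitions} we collect estimates for $\Lambda$-minimizing partitions that do not depend on the number of chambers. They rest on the local finiteness of optimal partitions, due to Massari and Tamanini \cite{MT}, and are proved in Appendix \ref{app}.

In section \ref{sec fixing} we prove Theorem \ref{thm fixing} by showing that a penalized problem has the same minimizers as the constrained one. For a single volume constraint this strategy is due to Esposito and Fusco \cite{EF}. The new point is to deform the whole cluster by the Newtonian field of one chamber. In section \ref{sec cubes} we deduce that an isoperimetric $N$-cluster is nearly perimeter minimizing, with no volume constraints, around all but $C\,N$ dyadic cubes of all sizes. Theorem \ref{thm bubbles} follows.

Section \ref{sec convergence} contains an ambient, qualitative version of the improved convergence theorem of \cite{LM}. In sections \ref{sec necks} and \ref{sec proof} we decompose a cluster in $\R^3$ into regions of bounded geometry and conical necks, and prove Theorem \ref{thm main}. Decompositions of this kind are familiar from the work of Anderson and Cheeger \cite{AC} and Edelen \cite{Ede}, and the counting of non-conical scales is in the spirit of \cite{CN,CS}. Theorem \ref{thm kelvin} is proved in section \ref{sec kelvin}.

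\section{Almost-minimizing partitions with arbitrarily many chambers}\label{sec partitions}

We use the compactness theorem for partitions \cite[Theorem 4.19 and Remark 4.20]{AFP}: a sequence of partitions with locally bounded perimeters has a subsequence which, after relabeling, converges to a partition. The labels are ordered by decreasing Gaussian measure. Thus a chamber whose volume in a fixed ball stays bounded below converges, along a subsequence, to a chamber of the limit.

\begin{lemma}\label{lem compact}
Let $A_k$ be open sets increasing to $A$, and let $\e_k\to0$. Assume that $P(\E_k;B)\le P(\F;B)+\Lambda\,\d(\E_k,\F)+\e_k$ for all balls $B\cc A_k$ and all competitors $\F$ in $B$. Then a relabeled subsequence converges to a $\Lambda$-minimizing partition $\E$ of $A$, and the perimeter measures converge weakly.
\end{lemma}

\begin{proof}
Filling a ball with a single label gives
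\begin{equation}\label{upper}
P(\E_k;B_{x,r})\le n\om_nr^{n-1}+\Lambda\om_nr^n+\e_k\,,
\end{equation}
so a subsequence converges to some $\E$. The set $D_k$ where the labels of $\E_k$ and $\E$ differ tends to zero locally in measure. Hence, for fixed $x$ and along a further subsequence, $\H^{n-1}(D_k\cap\pa B_{x,r})\to0$ for a.e. $r$.

Given a competitor $\F$ for $\E$ in such a ball, compare $\E_k$ with the partition equal to $\F$ inside the ball and to $\E_k$ outside. This gives $\limsup_kP(\E_k;B_{x,r})\le P(\F;B_{x,r})+\Lambda\,\d(\E,\F)$. Both assertions follow by lower semicontinuity, the second by taking $\F=\E$.
\end{proof}

\begin{theorem}\label{thm density}
There are dimensional constants $q$, $\eta$ and $C$ with the following property. If $\E$ is $\Lambda$-minimizing in $B_{x,2r}$ and $\Lambda r\le1$, then at most $q$ chambers have positive volume in $B_{x,r}$, and for every chamber $U$
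\begin{gather}
P(\E;B_{x,r})\le C\,r^{n-1}\,,\qquad P(U;B_{x,r/2})\le\frac Cr\,|U\cap B_{x,r}|\,,\label{perimeter}\\
|U\cap B_{x,r}|\ge\eta\,r^n\qquad\mbox{if }|U\cap B_{x,r/2}|>0\,.\label{density}
\end{gather}
\end{theorem}

The proof is given in Appendix \ref{app}. If $\E$ is $\Lambda$-minimizing in $\R^n$ with $\Lambda>0$, we can sum \eqref{perimeter} over a covering of bounded overlap with $r=1/\Lambda$, and obtain
\begin{equation}\label{cheeger}
P(U)\le C\,\Lambda\,|U|\qquad\mbox{for every chamber $U$.}
\end{equation}

The {\it deviation from minimality} of a partition in a ball $B$ is
\[
\Dev(\E;B)=P(\E;B)-\inf\{P(\F;B):\F\mbox{ is a competitor for $\E$ in }B\}\,.
\]
It is monotone with respect to inclusion of balls.

\begin{remark}\label{rem refine}
Let $\E$ be $\Lambda$-minimizing in $\R^n$. It is locally finite, so Almgren's regularity theorem applies: near $\H^{n-1}$-a.e. point, $\pa\E$ is a $C^1$-hypersurface separating two different chambers. Hence the partition $\E^\sharp$ into the connected components of $\R^n\setminus\pa\E$ has the same perimeter measure as $\E$. Merging labels turns a competitor for $\E^\sharp$ into one for $\E$. Therefore $\E^\sharp$ is $\Lambda$-minimizing, and $\Dev(\E^\sharp;B)\le\Dev(\E;B)$ for every ball $B$.
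\end{remark}

\section{Volume fixing with a dimensional constant}\label{sec fixing}

The next lemma inflates one chamber while nearly preserving all the other volumes. The point is that the second order cost in perimeter is only linear in $\Lambda$.

\begin{lemma}\label{lem inflate}
Let $\Lambda\ge2$, and let $\F$ be a cluster with bounded boundary which is $3\Lambda$-minimizing in $\R^n$. Assume that $w=|\F(i)|\in[1/2,2]$. Then there are $D\in\R$ and a smooth vector field $V$, with
\begin{equation}\label{V size}
|V|\le C\,,\qquad\int_{B_R}|V|\le C\,R\quad\forall R>0\,,
\end{equation}
such that for $|t|\le c/\log\Lambda$ the map $\Phi_t=\Id+tV$ is a diffeomorphism of $\R^n$, and
\begin{gather}
|P(\Phi_t(\F))-P(\F)-t\,D|\le C\,\Lambda\,t^2\,,\label{inflate P}\\
\int_{\R^n}\big|\det\nabla\Phi_t-1-t\,1_{\F(i)}\big|\le\frac{w\,|t|}8+C\,t^2\,.\label{inflate V}
\end{gather}
\end{lemma}

\begin{proof}
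Set $U=\F(i)$. Let $\Gamma$ be the fundamental solution of the Laplacian, and let $\varphi_\rho$ be a standard mollifier supported in $B_\rho$. Define
\[
V=\varphi_\rho*\nabla\Gamma*1_U\,,\qquad\mbox{so that}\qquad\Div V=\varphi_\rho*1_U\,.
\]
Then \eqref{V size} follows from $|\nabla\Gamma(x)|\le C|x|^{1-n}$ and $w\le2$. By \eqref{cheeger}, we can choose $\rho=c/\Lambda\le1/(3\Lambda)$ so that
\begin{equation}\label{leak}
\|\Div V-1_U\|_{L^1}\le\rho\,P(U)\le w/8\,.
\end{equation}
The kernel $\varphi_\rho*\nabla^2\Gamma$ is bounded by $C(\rho+|x|)^{-n}$, and thus $\|\nabla V\|_{L^\infty}\le C\log\Lambda$. Hence $|t\nabla V|\le1/2$ in the stated range of $t$, and $\Phi_t$ is a diffeomorphism.

By Plancherel's theorem, $H=\nabla(\nabla\Gamma*1_U)$ satisfies $\int|H|^2=w$. Jensen's inequality gives $|\nabla V|^2\le\varphi_\rho*|H|^2$. Using the first bound in \eqref{perimeter}, we find
\begin{equation}\label{L2}
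\int_{\R^n}|\nabla V|^2\le2\,,\qquad
\int_{\pa\F}|\nabla V|^2\,d\H^{n-1}\le C\int_{\R^n}|H(y)|^2\,\frac{P(\F;B_{y,\rho})}{\rho^n}\,dy\le C\,\Lambda\,.
\end{equation}
The Jacobian of $\Phi_t$ is $1+t\Div V+O(t^2|\nabla V|^2)$. Its tangential Jacobian on $\pa\F$ is $1+t\Div^{\pa\F}V+O(t^2|\nabla V|^2)$. The lemma follows from the area formula, \eqref{leak} and \eqref{L2}, with $D=\int_{\pa\F}\Div^{\pa\F}V$.
\end{proof}

We shall also use the following averaging fact. A set $U$ of finite volume meets the hyperplanes of a suitably translated cubic grid of side $s$ in total area at most $n|U|/s$.

\begin{proof}[Proof of Theorem \ref{thm fixing}]
{\it Step one}: We show that $I$ is continuous on $[0,\infty)^N$. Adding a distant ball to a minimizer gives $I(m+s^ne_i)\le I(m)+Cs^{n-1}$.

Conversely, let $U$ be the $i$-th chamber of a minimizer for $m+s^ne_i$. Choose a grid of side $s$ with $\sum_Q\H^{n-1}(U\cap\pa Q)\le2n|U|/s$. Order the cubes meeting $U$ by increasing ratio $\H^{n-1}(U\cap\pa Q)/|U\cap Q|$, and take the shortest initial segment that contains a volume at least $s^n$ of $U$. This volume is at most $2s^n$, so giving it to the exterior costs perimeter at most $4ns^{n-1}$. Restoring the surplus with a distant ball, we get $I(m)\le I(m+s^ne_i)+Cs^{n-1}$.

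\medskip

\noindent{\it Step two}: Let $\Lambda=L/r_{\min}$. By step one, the function $m'\mapsto I(m')+\Lambda\sum_h|m_h'-m_h|$ has a minimum point. By Almgren's theorem there is then a cluster $\F$, with bounded boundary and possibly with empty labels, that minimizes
\[
J(\F)=P(\F)+\Lambda\sum_{h=1}^N\big||\F(h)|-m_h\big|\,.
\]
This cluster is $2\Lambda$-minimizing in $\R^n$. To prove \eqref{fixing} it suffices to show that $\vol(\F)=m$ when $L$ is large.

Suppose that $w=|\F(i)|\ne m_i$. After rescaling we have $m_i=1$ and $\Lambda\ge L$. By {\it resetting} the $i$-th chamber we mean giving it to the exterior and replacing it with a distant ball of unit volume. This cancels the $i$-th penalty, leaves the other penalties unchanged, and increases the perimeter by at most $C$. Resetting in $\F$ shows that $\Lambda|w-1|\le C$. So $w\in[1/2,2]$ for $L$ large, and Lemma \ref{lem inflate} applies.

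Let $\sigma$ be the sign of $w-1$. We compare $\F$ with $\Phi_{-\sigma s}(\F)$ and let $s\to0^+$. By \eqref{inflate P} and \eqref{inflate V},
\begin{equation}\label{pressure}
\sigma D\le-\frac78\,\Lambda\,w\,.
\end{equation}
Next we move in the opposite direction, and compare $\F$ with the cluster obtained from $\Phi_{\sigma s}(\F)$ by resetting the $i$-th chamber. We get
\begin{equation}\label{gain}
0\le s\,\sigma D+\frac{\Lambda\,w\,s}8+C\Lambda s^2+C\le-\frac38\,\Lambda\,s+C\Lambda s^2+C\,.
\end{equation}
For $L$ large the choice $s=\Lambda^{-1/2}$ is admissible, and it gives $\sqrt\Lambda\le C$. This is a contradiction if $L$ is large in terms of $n$.
\end{proof}

\section{Counting bad cubes and bubbles}\label{sec cubes}

Theorem \ref{thm fixing} gives useful almost-minimality only at scales below $r_{\min}$. We now draw from it information at all scales. Given $\de\in(0,1)$, a dyadic cube $Q$ with center $x_Q$ and side $\ell\in2^{\Z}$ is {\it $\de$-good} for $\E$ if
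\[
\Dev(\E;B_{x_Q,\ell/\de})\le\de\,\ell^{n-1}\,,
\]
and {\it $\de$-bad} otherwise. Being good is more restrictive for smaller $\de$. Whenever we translate or dilate a partition, the dyadic grid is moved along with it.

\begin{theorem}\label{thm cubes}
An isoperimetric $N$-cluster in $\R^n$ has at most $C(n,\de)\,N$ dyadic cubes that are $\de$-bad.
\end{theorem}

\begin{proof}
Let $m=\vol(\E)$ and $r_h=m_h^{1/n}$. For $\rho>0$, let $m^\rho$ be obtained from $m$ by deleting the entries with $r_h<\rho$, and set $e(\rho)=\sum_{r_h<\rho}r_h^{n-1}$. Adding distant balls shows that $P(\E)\le I(m^\rho)+C\,e(\rho)$. Given any $N$-cluster $\F$, merge its chambers with $r_h<\rho$ into the exterior and apply \eqref{fixing} to $m^\rho$. We obtain
\begin{equation}\label{all scales}
P(\E)\le P(\F)+\frac{2L}\rho\,\d(\E,\F)+C\,e(\rho)\qquad\forall\rho>0\,.
\end{equation}

Consider $K$ bad cubes of side $\ell$ whose balls $B_{x_Q,\ell/\de}$ are disjoint. We can improve $\E$ in all these balls at once, and \eqref{all scales} gives
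\[
K\,\de\,\ell^{n-1}\le\frac{2L}\rho\,K\,\om_n\Big(\frac\ell\de\Big)^n+C\,e(\rho)\,.
\]
With $\rho=\rho_\ell=4L\om_n\de^{-n-1}\ell$ this yields $K\le C(n,\de)\,e(\rho_\ell)/\rho_\ell^{n-1}$. Each ball $B_{x_Q,\ell/\de}$ meets at most $C(n,\de)$ others of the same size, so a bound of the same form holds for the number of all bad cubes of side $\ell$. Finally,
\[
\sum_{\ell\in2^\Z}\frac{e(\rho_\ell)}{\rho_\ell^{n-1}}=\sum_{h=1}^N\ \sum_{\ell:\,\rho_\ell>r_h}\Big(\frac{r_h}{\rho_\ell}\Big)^{n-1}\le2N\,.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem doubling}
There are dimensional constants $\theta,\de_0>0$ with the following property. Let $Q$ be a $\de_0$-good cube of side $\ell$ for a partition of $\R^n$, and let $U$ be a chamber with $|U\cap Q|\ge\theta|Q|$. Then there is a dyadic cube $Q'$ of side $2\ell$ with $\dist(Q,Q')\le\ell$ and $|U\cap Q'|\ge\theta|Q'|$.
\end{lemma}

\begin{proof}
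Set $\theta=4^{-n}\eta/2$, and suppose that the statement fails for $\E_k$, $U_k$ and $\de_k\to0$. We may assume that $\ell=1$, and that $Q$ and the grid of side $2$ do not depend on $k$. By Lemma \ref{lem compact}, a subsequence converges to a $0$-minimizing partition of $\R^n$, and $U_k$ converges to a chamber $U$ with $|U\cap Q|\ge\theta$.

By \eqref{density} we have $|U\cap B_{y,1}|\ge\eta$ for some $y\in Q$. This ball meets at most $2^n$ dyadic cubes of side $2$, so one of them satisfies $|U\cap Q'|\ge2\theta|Q'|$. Then $|U_k\cap Q'|\ge\theta|Q'|$ for large $k$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm bubbles}]
Let $U$ be a bubble of $\E$. By Remark \ref{rem refine}, every cube that is $\de_0$-good for $\E$ is $\de_0$-good for $\E^\sharp$. Start from a dyadic cube contained in $U$, and apply Lemma \ref{lem doubling} to $\E^\sharp$ for as long as the current cube is $\de_0$-good for $\E$. Since $|U|<\infty$, the process stops at a $\de_0$-bad cube $Q$ with $|U\cap Q|\ge\theta|Q|$. Bubbles are disjoint, so each cube arises from at most $1/\theta$ of them. We conclude by Theorem \ref{thm cubes}.
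\end{proof}

\section{Ambient improved convergence}\label{sec convergence}

From now on $n=3$. We use the regularity theory of Taylor \cite{Tay} and David \cite{Dav1,Dav2} in the following form.

\begin{theoremletter}\label{thm taylor}
There is $\a\in(0,1)$ with the following properties. If $\E$ is $\Lambda$-minimizing in an open set $A\subset\R^3$, then $\pa\E$ is a Plateau set in $A$ and its tangent cones are model cones.

Suppose moreover that $\E$ is the limit of $\Lambda$-minimizing partitions $\E_k$ of $A$ whose faces have constant mean curvature. Then $\pa\E_k\to\pa\E$ locally in Hausdorff distance. If $X$ is the tangent cone to $\pa\E$ at a point $x$, then there are $r>0$, points $x_k\to x$ and, for large $k$, embeddings $\Phi_k:B_{2r}\to\R^3$ such that
\[
\Phi_k(0)=x_k\,,\quad B_{x_k,r}\subset\Phi_k(B_{2r})\,,\quad\Phi_k(X\cap B_{2r})\cap B_{x_k,r}=\pa\E_k\cap B_{x_k,r}\,,
\]
and such that $\Phi_k$ and $\Phi_k^{-1}$ are bounded in $C^{1,\a}$ uniformly in $k$.
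\end{theoremletter}

This is contained in \cite[Theorems 1.1, 3.1 and 3.2]{LM}. Those results are stated for finite clusters in the whole space, but their proofs are local, and by Theorem \ref{thm density} the number of chambers is locally bounded. They assume that the open faces of $\E$ are of class $C^{2,1}$. This holds here, since these faces are $C^1$-limits of graphs with constant mean curvature. We need no regularity beyond $C^{1,\a}$ at singular points.

Let $S$ be a Plateau set in $A$. We say that $S_k\to S$ {\it tamely} in $A$ if every point of $A$ has a neighborhood $W$ on which, for large $k$, there are $C^{1,\a}$-embeddings $g_k:W\to\R^3$ with
\[
g_k\to\Id\quad\mbox{in }C^1(W)\,,\qquad g_k^{-1}(S_k)=S\cap W\,.
\]
In Theorem \ref{thm taylor}, a subsequence of $\pa\E_k$ converges tamely to $\pa\E$. Indeed, a subsequence of $\Phi_k$ converges in $C^1$ to a $C^{1,\a}$-embedding $\Phi$. By Hausdorff convergence, $\Phi$ parametrizes $\pa\E$ near $x$. We take $g_k=\Phi_k\circ\Phi^{-1}$, and diagonalize over a countable covering of $A$.

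To glue these local maps we use that the strata of a model cone are relatively open {\it convex} cones.

\begin{lemma}\label{lem strata}
There is $c>0$ with the following property. Let $X$ be a model cone, and let $g:B_{y,s}\to\R^3$ be a $C^1$-embedding with $|g-\Id|\le c\,s$ and $g^{-1}(X)=X\cap B_{y,s}$. Then the segment from $y$ to $g(y)$ lies in a single stratum of $X$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the stratum containing $y$. The differential of $g$ maps tangent cones onto tangent cones, so $g$ preserves the dimension of the stratum through a point. Hence it maps the connected set $\Sigma\cap B_{y,s}$ into one stratum $\Sigma'$ of the same dimension. It suffices to show that $\Sigma'=\Sigma$, which is clear for a vertex.

Otherwise, fix a unit vector $v\in\Sigma$. If $\Sigma'\ne\Sigma$, there is a linear function which is positive on $\Sigma$ and nonpositive on $\Sigma'$. So the point $y+sv/2\in\Sigma$ has distance at least $c_1s$ from $\Sigma'$. Up to rotations there are finitely many pairs $(\Sigma,\Sigma')$, so $c_1$ is an absolute constant, and we have a contradiction if $c<c_1$.
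\end{proof}

\begin{proposition}\label{prop gluing}
Let $S_k\to S$ tamely in $A$, and let $K\subset A$ be compact. For large $k$ there are $C^{1,\a}$-diffeomorphisms $f_k$ of $\R^3$ such that $\|f_k-\Id\|_{C^1(\R^3)}\to0$ and $f_k^{-1}(S_k)=S$ on a fixed neighborhood of $K$.
\end{proposition}

\begin{proof}
Write $K$ as a finite union of compact sets $K_1,\dots,K_p$. We may assume that each $K_i$ lies in an open set $W_i$ on which maps $g_k$ as above are defined, and on which $S$ is a model cone in suitable $C^{1,\a}$-coordinates.

Tame convergence is preserved when $S_k$ is pulled back by diffeomorphisms tending to $\Id$ in $C^1$. We can thus argue by induction, and assume that $S_k=S$ on an open set $O$ containing $K_1\cup\dots\cup K_{i-1}$. Fix a smaller neighborhood $O'\cc O$ of this compact set, and a cut-off function $\chi$ supported in $W_i$ and equal to $1$ near $K_i$. In the coordinates of $W_i$ set
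\[
f_k=\Id+\chi\,(g_k-\Id)\,,
\]
and extend $f_k$ by the identity. Then $f_k\to\Id$ in $C^1$, so $f_k$ is a diffeomorphism for large $k$. Near $K_i$ we have $f_k^{-1}(S_k)=S$.

If $y\in O'$ lies in the support of $\chi$, then $g_k$ maps a ball of fixed radius around $y$ into $O$. So $g_k^{-1}(S)=S$ on that ball. By Lemma \ref{lem strata}, $f_k(y)\in S$ if and only if $y\in S$. Since $f_k(y)\in O$, we conclude that $f_k^{-1}(S_k)=S$ on $O'$ as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm shapes}]
Normalize $r_{\min}=1$. Then $\E^\sharp$ is $2L$-minimizing, by Theorem \ref{thm fixing} and Remark \ref{rem refine}. By \eqref{density}, in any dimension, a bubble $U$ has volume at least $c$ in the ball of radius $1/(2L)$ around each of its points. Thus $|U|\ge c$, and since $U$ is connected its diameter is at most $C|U|$.

Now let $U_k$ be bubbles of normalized isoperimetric clusters $\E_k$ in $\R^3$, with $|U_k|\le M$. After translations, $U_k\subset B_R$ for a fixed $R$. Along a subsequence, $\pa\E_k$ converges tamely in $\R^3$ to a Plateau set $S$. Apply Proposition \ref{prop gluing} with $K=\overline B_{R+1}$. Then $f_k^{-1}(U_k)$ is one of the finitely many components of $\R^3\setminus S$ contained in $B_{R+1}$. So infinitely many $U_k$ have the same shape.
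\end{proof}

For an isoperimetric cluster $\E$, let $Z_\de(\E)$ be the set of the centers of its $\de$-bad cubes. Away from this set we have compactness at every scale.

\begin{lemma}\label{lem tame}
Let $\E_k$ be isoperimetric clusters in $\R^3$, with any numbers of chambers, and let $A$ be open. Assume that either $r_{\min}(\E_k)$ is bounded away from zero, or $A\cap Z_{\de_k}(\E_k)=\emptyset$ for some $\de_k\le\de_0$. Then a relabeled subsequence converges in $A$ to a partition $\E$, and $\pa\E_k\to\pa\E$ tamely in $A$.
\end{lemma}

\begin{proof}
The first case follows from Theorem \ref{thm fixing}, Lemma \ref{lem compact} and Theorem \ref{thm taylor}. In the second case all dyadic cubes contained in $A$ are $\de_0$-good. As in \eqref{upper}, the perimeters are locally bounded in $A$, so we may assume that $\E_k\to\E$ there. We claim that
\begin{equation}\label{nonvanishing}
|\E_k(h)\cap B_{y,s}|\ge c\,s^3\qquad\mbox{whenever $y\in\E_k(h)$ and $B_{y,s}\subset A$.}
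\end{equation}
Indeed, iterate Lemma \ref{lem doubling} starting from a small cube in $\E_k(h)$ that contains $y$. The cube of side $\ell$ so obtained lies in $B_{y,C\ell}$, so we can continue until $\ell\ge cs$.

By \eqref{nonvanishing}, each compact subset of $A$ meets a bounded number of chambers of $\E_k$, and $\E$ is locally finite. Given $x\in A$, we can therefore choose $s$ so that $B_{x,2s}\cc A$ and every chamber of $\E$ with positive volume in $B_{x,2s}$ has positive volume in $B=B_{x,s}$. By \eqref{nonvanishing} again, $\E_k$ and $\E$ have exactly the same labels in $B$ for large $k$.

We can now use Almgren's volume-fixing variations \cite[Theorem 29.14 and Corollary 29.17]{Mag}, placed at interface points of $\E$ in the connected set $B$. They provide $r_0>0$ and $C_1$, independent of $k$, with the following property. If $k$ is large and $\F$ is a competitor for $\E_k$ in $B_{x,r_0}$ using only these labels, then there is $\F'$ with
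\[
\vol(\F')=\vol(\E_k)\,,\qquad P(\F')\le P(\F)+C_1\,P(\E_k;B)\,\d(\E_k,\F)\,.
\]
Since $\E_k$ is isoperimetric, it is $\Lambda$-minimizing in $B_{x,r_0}$ with $\Lambda$ independent of $k$. We conclude by Theorem \ref{thm taylor}.
\end{proof}

\section{Conical necks}\label{sec necks}

We first record a Bernstein property, obtained by a standard argument; compare \cite{Dav1}.

\begin{lemma}\label{lem bernstein}
If $\E$ is $0$-minimizing in $\R^3$, then $\pa\E$ is a translate of a model cone.
\end{lemma}

\begin{proof}
Assume $\pa\E\ne\emptyset$. By Lemma \ref{lem compact} and the monotonicity formula, a sequence of blow-downs of $\E$ converges to a conical $0$-minimizing partition. By Theorem \ref{thm taylor}, its boundary is a nonempty model cone $X$. The same theorem, applied at the origin, shows that some point $y\in\pa\E$ has a tangent cone of the same kind as $X$. Then $r^{-2}P(\E;B_{y,r})$ has the same limit at $0$ and at $\infty$, so $\pa\E$ is a cone with vertex $y$.
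\end{proof}

An {\it $\e$-chart} for a closed set $S$ at $(z,r)$ is a pair $(g,X)$, where $X$ is a model cone and $g$ is a $C^{1,\a}$-embedding of $A_r=\{r/8<|x|<8r\}$ into $\R^3$, such that
\[
|g(x)-z-x|\le\e\,r\,,\qquad|\nabla g-\Id|\le\e\,,\qquad g^{-1}(S)=X\cap A_r\,.
\]

\begin{lemma}\label{lem neck}
There is $\e_0\in(0,1/100)$ with the following property. Let $a<b$ be integers, and let $(g_j,X_j)$ be $\e_0$-charts for $S$ at $(z,2^j)$ for $a\le j\le b$. Then there are a rotation $O$ with $O(X_b)=X_a$, and a $C^{1,\a}$-diffeomorphism $G$ from the shell $\{2^a\le|x|\le2^b\}$ onto the closed region between $g_a(\pa B_{2^a})$ and $g_b(\pa B_{2^b})$, such that:
\begin{itemize}
\item $G^{-1}(S)=X_b$ on the shell;
\item $G=g_b$ near $\pa B_{2^b}$, and $G=g_a\circ O$ near $\pa B_{2^a}$.
\end{itemize}
\end{lemma}

\begin{proof}
Here ``close'' means close in the scale-invariant sense, with an error that vanishes as $\e_0\to0$. The cones $X_j$ and $X_{j-1}$ are close in Hausdorff distance on an annulus. So they are of the same kind, and $X_{j-1}=R_j(X_j)$ for a rotation $R_j$ close to $\Id$. The map
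\[
h_j=g_j^{-1}\circ g_{j-1}\circ R_j
\]
is $C^1$-close to $\Id$ on $\{2^{j-2}<|x|<2^{j+1}\}$, and $h_j^{-1}(X_j)=X_j$ there.

Let $\chi_j$ be a radial cut-off function equal to $0$ near $\pa B_{2^j}$ and to $1$ near $\pa B_{2^{j-1}}$, with $|\nabla\chi_j|\le C2^{-j}$. Set $O_b=\Id$, $O_{j-1}=R_jO_j$, and
\[
G=g_j\circ\big(\Id+\chi_j\,(h_j-\Id)\big)\circ O_j\qquad\mbox{on }\{2^{j-1}\le|x|\le2^j\}\,.
\]
These definitions match, because $G=g_j\circ O_j$ near each $\pa B_{2^j}$. Lemma \ref{lem strata} gives $G^{-1}(S)=X_b$.

On any two consecutive dyadic shells, $G-z$ is $C^1$-close to a rotation, and hence it is an embedding there. Since $|G(x)-z|/|x|$ is close to $1$, the map $G$ is injective on the whole shell. Its image is thus the region between the images of the two boundary spheres. We take $O=O_a$.
\end{proof}

Given an isoperimetric cluster $\E$ and $\de>0$, we say that $j\in\Z$ is {\it free for $z$} if
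\[
Z_\de(\E)\cap\{x:\de\,2^j<|x-z|<2^j/\de\}=\emptyset\,.
\]
We say that $j$ is {\it conical for $z$} if $\pa\E$ has an $(\e_0/2)$-chart at $(z,2^j)$.

\begin{proposition}\label{prop conical}
There are absolute constants $\de\le\de_0$ and $C$ with the following property. Let $\E$ be an isoperimetric cluster in $\R^3$ and $z\in\R^3$. In any interval of integers which are all free for $z$, at most $C$ integers are not conical for $z$.
\end{proposition}

\begin{proof}
{\it Step one}: Let $\de_k\to0$, and let $j_k$ be free for $z_k$ with respect to $\E_k$ and $\de_k$. Rescale so that $z_k=0$ and $j_k=0$. A unit dyadic cube containing a point of $\pa B_2$ has its center in $\{1<|x|<3\}$, so it is $\de_k$-good. Thus $\Dev(\E_k;B_{1/(2\de_k)})\le\de_k$ for large $k$.

By Lemmas \ref{lem compact} and \ref{lem bernstein}, a subsequence converges, together with its perimeter measures, to a partition whose boundary $S$ is a translate of a model cone. By Lemma \ref{lem tame}, we may also assume that $\pa\E_k\to S$ tamely in $\R^3\setminus\{0\}$.

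The function $\vartheta(r)=r^{-2}\H^2(S\cap B_r)$ is nondecreasing and bounded by the density of $T$. Suppose that $\vartheta(r)=\vartheta(r')$ for some $r<r'$. The faces of $S$ are unbounded, so by the monotonicity formula every face meeting $B_{r'}$ lies in a plane through the origin. Then every edge meeting $B_{r'}$ lies on a line through the origin, and a vertex in $B_{r'}$ must be the origin. So $S$ coincides in $B_{r'}$ with a model cone. In particular $\vartheta(r)$ belongs to the set $\Theta$ of the four possible densities of model cones.

\medskip

\noindent{\it Step two}: Set $\vartheta_j=4^{-j}P(\E;B_{z,2^j})$. There is $\gamma>0$ such that, if $\de$ is small enough and $j$ is free for $z$, then $\vartheta_j\le C$ and:
\begin{enumerate}
\item[(a)] if $\vartheta_{j+4}-\vartheta_j<\gamma$, then $j$ is conical for $z$;
\item[(b)] if $\vartheta_{j+1}<\vartheta_j$, then both numbers lie within $\gamma/10$ of the same element of $\Theta$.
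\end{enumerate}
Indeed, if (a) failed along $\gamma_k,\de_k\to0$, the limit $S$ of step one would satisfy $\vartheta(16)=\vartheta(1)$. It would then be a model cone in $B_{16}$, and Proposition \ref{prop gluing} would provide the missing charts. With $\gamma$ now fixed, a failure of (b) along $\de_k\to0$ would give $\vartheta(2)=\vartheta(1)\in\Theta$, again a contradiction.

Let $\psi(t)$ be the measure of $\{s\in[0,t]:\dist(s,\Theta)>\gamma/10\}$. By (b), $\psi(\vartheta_j)$ is nondecreasing along an interval of free integers. It is also bounded. If $j$ is free and not conical, (a) gives $\psi(\vartheta_{j+4})-\psi(\vartheta_j)\ge\gamma/5$. This can happen for at most $C/\gamma$ integers of the interval.
\end{proof}

\section{Proof of the finiteness theorem}\label{sec proof}

We now prove Theorem \ref{thm main}. Fix $\de$ as in Proposition \ref{prop conical}. For an isoperimetric $N$-cluster $\E$ in $\R^3$, set $Z=Z_\de(\E)$ and define $j_*\in\Z$ by $2^{j_*}\le r_{\min}<2^{j_*+1}$. By section \ref{sec cubes}, $1\le\#Z\le C\,N$.

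\subsection{Proof of statement (i)}
{\it Step one}: We organize $Z$ into nested nets, a standard device in computational geometry \cite{HM}. List its points as $z_1,z_2,\dots$, each time choosing a point farthest from the previous ones. Let $d_i$ be the distance from $z_i$ to the previous points, with $d_1=\infty$. Then $Z(t)=\{z_i:d_i\ge t\}$ is $t$-separated, and each point of $Z$ has distance less than $t$ from $Z(t)$.

Call $(z,j)$ a {\it node} if $j\ge j_*$ and $z\in Z(2^j)$. A node is {\it regular} if $j>j_*$ and $j$ is both free and conical for $z$, and it is {\it exceptional} otherwise. We claim that there are at most $C\,N$ exceptional nodes.

Suppose that $j$ is not free for $z$. Pick $z'\in Z$ with $\de2^j<|z-z'|<2^j/\de$, and set $t=|z-z'|/3$. There are two distinct points of $Z(t)$ within distance $t$ of $z$ and of $z'$ respectively. The later of the two, say $z_i$, satisfies
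\[
t\le d_i\le5t\,,\qquad|z-z_i|\le4t\,.
\]
We charge the node $(z,j)$ to $z_i$. For a given $z_i$ there are at most $C$ possible values of $j$. For each of them there are at most $C$ possible points $z$, because $Z(2^j)$ is separated. So there are at most $C\,N$ nodes which are not free.

For each $z$, these nodes cut the range of $j$ into intervals of free integers, and the total number of such intervals is at most $C\,N$. The claim follows from Proposition \ref{prop conical}. It also follows that the regular nodes form at most $C\,N$ {\it chains} $\{(z,j):j\in\mathcal I\}$, where each $\mathcal I$ is an interval of integers.

\medskip

\noindent{\it Step two}: To each node we associate the set
\[
W(z,j)=\{x:|x-z|\le5\cdot2^j\,,\ \dist(x,Z)\ge2^{j+1}\}\,,
\]
where the second condition is dropped when $j=j_*$. These sets cover $\R^3$. To see this, given $x$, take the least $j\ge j_*$ with $\dist(x,Z)<2^{j+2}$ and a point $z\in Z(2^j)$ nearest to $x$.

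There is an absolute bound on the number of strata of $\pa\E$ that meet a ball $B_{x,r}$, provided that $B_{x,2r}\cap Z=\emptyset$ or $r\le r_{\min}$. Otherwise, after rescaling to $r=1$, Lemma \ref{lem tame} would give a tamely convergent sequence with unboundedly many strata meeting $\overline B_1$. This is impossible, since finitely many of the neighborhoods in the definition of tame convergence cover $\overline B_1$. Hence each $W(z,j)$ meets at most $C$ strata, and the exceptional nodes account for at most $C\,N$ strata.

For a regular node, $W(z,j)$ lies in the image of a chart at $(z,2^j)$. Every stratum that meets this image also meets the images of the adjacent charts in the same chain. So all the charts of a chain meet the same strata, at most $14$ in number. The chains therefore account for at most $C\,N$ strata as well. This proves (i).

\subsection{Proof of statement (ii)}
Fix $N$, and let $\E_k$ be a sequence of isoperimetric $N$-clusters. Write $S_k=\pa\E_k$ and $Z_k=Z_\de(\E_k)$. It suffices to find a subsequence along which any two of the sets $S_k$ are mapped onto each other by a $C^{1,\a}$-diffeomorphism of $\R^3$. Indeed, the finitely many bubbles can then be assigned to the chambers in only finitely many ways. We pass to subsequences freely. In particular, we assume that $\#Z_k$ is constant, and we regard the points of $Z_k$ as sequences.

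\medskip

\noindent{\it Step one}: We decompose $\R^3$ into bodies and necks. Let $\mathcal J_k$ consist of $j_*=j_*(\E_k)$ and of all $j>j_*$ which, for some $z\in Z_k$, are not free or not conical. By Proposition \ref{prop conical}, $\#\mathcal J_k$ is bounded in terms of $N$. We can thus find powers of two $t^0_k,\dots,t^p_k$ with
\[
t_k^p=2^{j_*}\,,\qquad t^{i+1}_k/t^i_k\to0\,,
\]
such that every $2^j$ with $j\in\mathcal J_k$ is comparable to one of them, uniformly in $k$. Then every distance between points of $Z_k$ is either at most $t^p_k$ or comparable to some $t^i_k$.

Call two points of $Z_k$ {\it $i$-equivalent} if their distance is $O(t^i_k)$. All points are $0$-equivalent, and points which are not $i$-equivalent have distance much larger than $t_k^i$. Choose a representative in each class, for each $i$. Let $R$ be a large power of two.

The {\it body} of an $i$-class with representative $z$ is
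\[
B_{z,Rt^i_k}\setminus\bigcup_{z'}B_{z',t^i_k/R}\,,
\]
where $z'$ ranges over the representatives of the $(i+1)$-classes contained in that class. For $i=p$ no balls are removed, and for $i=0$ the outer ball is replaced by $\R^3$. The {\it neck} of $z'$ is the shell centered at $z'$ with radii $R\,t^{i+1}_k$ and $t^i_k/R$.

We fix $R$ so large that, for all large $k$, the following holds. The removed balls of each body, enlarged ten times, are disjoint and lie in $B_{z,Rt_k^i/10}$. Every dyadic radius of a neck is conical for its center. Every dyadic radius $2^j\ge Rt^0_k$ is conical for the representative $z$ of the $0$-class. Since $S_k$ is bounded, the cones at these last radii are all empty, so $S_k\subset B_{z,Rt^0_k}$. Bodies and necks tile $\R^3$, in a pattern that does not depend on $k$.

\medskip

\noindent{\it Step two}: We identify the bodies. Fix a body, and let $T_k(x)=(x-z)/t^i_k$. If $i<p$, the only limit points of $T_k(Z_k)$ in $\R^3$ are the limits of the points $T_k(z')$. By Lemma \ref{lem tame}, $T_k(S_k)$ converges tamely away from these points. If $i=p$, it converges tamely in all of $\R^3$, by the first case of that lemma.

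Let $K$ be $\overline B_{10R}$, minus the balls of radius $1/(10R)$ around these limit points when $i<p$. Let $f_k$ be given by Proposition \ref{prop gluing}. Fix a large $k_0$, and for $k\ge k_0$ set
\[
\phi_k=T_k^{-1}\circ f_k\circ f_{k_0}^{-1}\circ T_{k_0}\,.
\]
Then $\phi_k^{-1}(S_k)=S_{k_0}$ on the body of index $k_0$, and on the images of the charts at its boundary spheres.

Consider one of these spheres, with center $y_k$ and radius $s_k$. Choose an $(\e_0/2)$-chart $(g,X)$ for $S_{k_0}$ at $(y_{k_0},s_{k_0})$, and set
\[
g^k(x)=\phi_k\big(g(s_{k_0}x/s_k)\big)\,.
\]
The ratio $s_k/t_k^i$ is constant, $T_k(y_k)$ converges, and $f_k\to\Id$ in $C^1$. So, if $k_0$ is large, $(g^k,X)$ is an $\e_0$-chart for $S_k$ at $(y_k,s_k)$.

We replace each boundary sphere by the nearby surface $g^k(\pa B_{s_k})$, and we modify bodies and necks accordingly. For $k,l\ge k_0$, the map $\phi_l\circ\phi_k^{-1}$ sends the modified body of index $k$ onto that of index $l$, and it takes $S_k$ to $S_l$ there. Near each boundary surface it is given by
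\begin{equation}\label{transition}
g^k(x)\mapsto g^l(s_l\,x/s_k)\,.
\end{equation}

\medskip

\noindent{\it Step three}: We extend these maps across the necks. Fix a neck. By step two, it has a chart with cone $X$ at its outer end and a chart with cone $X'$ at its inner end, where $X$ and $X'$ do not depend on $k$. Apply Lemma \ref{lem neck} with these end charts. We obtain a parametrization $G_k$ of the modified neck by a round shell, and a rotation $O_k$ with $O_k(X)=X'$.

The rotations taking $X$ to $X'$ form a coset of a closed subgroup of $SO(3)$, so this set has finitely many components. We may assume that all the $O_k$ lie in the same one. Then $O_l^{-1}O_k$ is joined to $\Id$ by a smooth path of rotations preserving $X$. Hence there is a diffeomorphism
\[
\tau(x)=\lambda(|x|)\,O(|x|)\,\frac{x}{|x|}\,,\qquad\lambda'>0\,,\quad O(r)\in SO(3)\,,\quad O(r)(X)=X\,,
\]
from the $k$-th round shell onto the $l$-th one, with the following behavior at the ends. Near the outer sphere $\tau$ is a dilation, and near the inner sphere it is a dilation composed with $O_l^{-1}O_k$.

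The map $G_l\circ\tau\circ G_k^{-1}$ sends the $k$-th modified neck onto the $l$-th one and takes $S_k$ to $S_l$. It agrees with \eqref{transition} near both ends. The maps defined on the bodies and on the necks therefore form a $C^{1,\a}$-diffeomorphism of $\R^3$ taking $S_k$ onto $S_l$. This completes the proof of Theorem \ref{thm main}.

\section{Existence of an optimal foam}\label{sec kelvin}

\begin{proof}[Proof of Theorem \ref{thm kelvin}]
{\it Step one}: We set up a penalized problem. For $R$ large, let $g_R$ be a smooth function with $g_R=-4$ on $B_R$, $g_R=1$ outside $B_{2R}$, $|g_R|\le4$ and $|\nabla g_R|\le C/R$. Let $\Lambda\ge6$ be an absolute constant to be chosen. Among partitions $\{\F(h)\}_{h\ge0}$ of $\R^3$ we minimize
\[
J_R(\F)=P(\F)+\Lambda\sum_{h\ge1}\big(|\F(h)|-1\big)_++\int_{\R^3\setminus\F(0)}g_R\,.
\]
Along a minimizing sequence, $P(\F)$ and $|\R^3\setminus\F(0)|$ are bounded. A minimizer $\F_R$ therefore exists, by compactness and lower semicontinuity.

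This minimizer is $3\Lambda$-minimizing. By Theorem \ref{thm density}, it has bounded boundary and finitely many chambers. Splitting the chambers with $h\ge1$ into their components does not increase $J_R$, so we may assume that they are connected.

\medskip

\noindent{\it Step two}: We claim that $|\F_R(h)|\le1$ for all $h\ge1$, if $\Lambda$ is large. Suppose that $w=|\F_R(i)|>1$. Cutting this chamber into new chambers along a unit grid cancels its penalty and costs perimeter at most $3w$. So $\Lambda(w-1)\le3w$, which gives $w\le2$, and Lemma \ref{lem inflate} applies.

Under $\Phi_t$, the last term of $J_R$ changes by at most
\[
\frac{C|t|}R\int_{B_{3R}}|V|+4\int_{\R^3}|\det\nabla\Phi_t-1|\le C\,|t|\,,
\]
by \eqref{V size} and \eqref{inflate V}. As in \eqref{pressure}, we get $D\le-\frac78\Lambda w+C$. Next we compare $\F_R$ with $\Phi_s(\F_R)$, after cutting the $i$-th chamber of the latter along a unit grid. As in \eqref{gain},
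\[
0\le-\tfrac38\,\Lambda\,s+C\Lambda s^2+C\,.
\]
For $s=\Lambda^{-1/2}$ and $\Lambda$ large this is false, and the claim is proved. We fix such a $\Lambda$. By \eqref{density}, the chambers with $h\ge1$ have volume at least $c$ and diameter at most $C$.

\medskip

\noindent{\it Step three}: We show that $\F_R(0)$ does not meet $B_{R/2}$ when $R$ is large. Let $u(r)=|\F_R(0)\cap B_r|$. Cutting $\F_R(0)\cap B_r$ into new chambers along a unit grid gives $4u(r)\le u'(r)+3u(r)$ for a.e. $r<R$. Hence
\[
u(1+R/2)\le e^{1-R/2}\,|B_R|\to0\qquad\mbox{as }R\to\infty\,,
\]
and we conclude by \eqref{density}.

\medskip

\noindent{\it Step four}: We pass to the limit. Since $g_R$ is constant on $B_R$, the faces of $\F_R$ in $B_R$ have constant mean curvature. Along a sequence $R\to\infty$, the partitions $\F_R$ converge to a foam $\E$, and their boundaries converge tamely. By Proposition \ref{prop gluing} and the diameter bound, each chamber of $\E$ is diffeomorphic to a chamber of $\F_R$ for large $R$, and so it is connected. The bounds on volumes and diameters, and the constancy of the mean curvature, pass to the limit. Since $\E$ is $3\Lambda$-minimizing, the proof of Theorem \ref{thm shapes}, applied to translates of $\E$, shows that there are finitely many shapes. This proves (iii).

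Let the foam $\F$ be a competitor for $\E$ in a ball. Glue it to $\F_R$ across a slightly larger sphere, as in the proof of Lemma \ref{lem compact}. The chambers involved lie in a fixed bounded set, so the penalty of the glued partition tends to zero. The last term of $J_R$ is unchanged, by step three. The minimality of $\F_R$ then gives (i).

Finally, let $Q$ be a cube of side $R$ and let $\e>0$. By the definition of $\kappa$ and by averaging over translations, some foam $\F$ satisfies $P(\F;Q)\le(\kappa+\e)R^3$. Replace $\E$ by $\F$ inside $Q$, using new labels. The result is a foam, and the cut along $\pa Q$ costs at most $6R^2$. So (i) implies (ii).
\end{proof}

\appendix

\section{Proof of Theorem \ref{thm density}}\label{app}

Local finiteness of optimal partitions is due to Massari and Tamanini \cite{MT}, and step one below is the classical infiltration lemma, see \cite[Lemma 30.2]{Mag}. We include the argument because we need dimensional constants. The first bound in \eqref{perimeter} is \eqref{upper}.

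\medskip

\noindent{\it Step one}: Let $\E$ be $\Lambda$-minimizing in $B_{x,r}$, with $\Lambda r\le1$. Let $G$ be a union of chambers such that $B_{x,r}\setminus G$ is covered, up to a null set, by $q\ge1$ other chambers. Set $u(s)=|G\cap B_{x,s}|$. Give $G\cap B_{x,s}$ to the one among these $q$ chambers that has the largest interface with it. For a.e. $s<r$ this yields
\begin{equation}\label{infiltration}
P(G;B_{x,s})\le q\,\big(u'(s)+\Lambda\,u(s)\big)\,.
\end{equation}
By the isoperimetric inequality, $n\om_n^{1/n}u^{1-1/n}\le(q+1)u'+q\Lambda u$. If $u(r)\le\eta\,r^n$ with $\eta=\eta(n,q)$ small, the last term can be absorbed, and $(u^{1/n})'\ge c(n,q)$ wherever $u>0$. Decreasing $\eta$ if necessary, we conclude that
\begin{equation}\label{elimination}
|G\cap B_{x,r}|\le\eta(n,q)\,r^n\qquad\Longrightarrow\qquad|G\cap B_{x,r/2}|=0\,.
\end{equation}

We record a consequence. Suppose that $\Lambda$-minimizing partitions $\E_k$ converge to $\E$, and that $\E$ has only $q$ chambers in a neighborhood of a compact set $K$. Then, for large $k$, $\E_k$ has at most $q$ chambers near $K$. This follows from \eqref{elimination}, with $G$ the union of all the other chambers of $\E_k$.

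\medskip

\noindent{\it Step two}: Every $\Lambda$-minimizing partition is locally finite. Its boundary is a varifold with bounded mean curvature, so the monotonicity formula holds, regardless of the number of chambers. By Lemma \ref{lem compact}, at each point a sequence of blow-ups converges to a $0$-minimizing partition $\mathcal C$ of $\R^n$ whose chambers are cones. By step one, it suffices to show that every such $\mathcal C$ has finitely many chambers.

Let $W$ be the subspace of translations that preserve each chamber of $\mathcal C$. We argue by descending induction on $\dim W$. If $W=\R^n$, there is a single chamber. Otherwise, let $y\in W^\perp$ be a unit vector. A blow-up of $\mathcal C$ at $y$ is invariant under $W+\R y$, and so it has finitely many chambers. By step one, $\mathcal C$ has finitely many chambers near $y$. Finitely many such neighborhoods cover the unit sphere of $W^\perp$. By invariance under dilations and under $W$, the partition $\mathcal C$ is finite.

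\medskip

\noindent{\it Step three}: Suppose that no dimensional constant $q$ exists. After rescaling, there are $1$-minimizing partitions of $B_2$ with unboundedly many chambers in $B_1$. By Lemma \ref{lem compact} a subsequence converges, and by step two the limit has finitely many chambers near $\overline B_1$. This contradicts step one.

With $q=q(n)$ at hand, take $G=U$ in step one. Then \eqref{elimination} gives \eqref{density}, and integrating \eqref{infiltration} over $s\in(r/2,r)$ gives the second bound in \eqref{perimeter}. \qed

\end{document}
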